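\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.15in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{Thm}{Theorem}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Ex}{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S}
\newcommand{\M}{\mathcal M}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\cs}{cs}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Var}{Var}

\title[Onofri inequalities, rigidity and isoperimetry]{Onofri inequalities, rigidity and isoperimetry:\\ optimal bounds from curvature and spectral gap}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the optimal lower bound for the isoperimetric profile of a closed Riemannian manifold in terms of its dimension, a lower bound on its Ricci curvature and its spectral gap. This is a L\'evy-Gromov inequality in which the first eigenvalue plays the part usually given to the diameter. On surfaces it yields the optimal range of rigidity for the Liouville equation, and the optimal constant in the Moser-Trudinger-Onofri inequality, as functions of the curvature bound and of the spectral gap. The curvature may have any sign. In every dimension it yields the sharp form of Buser's inequality, which reads $\lambda_1\le\pi^2h^2/4$ when the Ricci curvature is nonnegative. We give applications to weights without symmetry in the plane and to the Keller-Segel model in convex domains.
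\end{abstract}

\maketitle

Let $(\M,g)$ be a smooth closed connected Riemannian manifold of dimension $d\ge2$. We write $n=d-1$ and fix a real number $k$, of any sign, such that
\begin{equation}\label{Ric}
\Ric\ge n\,k\,g\,.
\end{equation}
We denote by $\mu$ the Riemannian measure divided by $\vol(\M)$, and by $\lambda_1$ the smallest positive eigenvalue of $-\Delta$. Let $\sn$ be the solution of $\phi''+k\,\phi=0$ with $\sn(0)=0$ and $\sn'(0)=1$, and let $\cs=\sn'$. A number $R\in(0,\infty)$ is \emph{admissible} if $k\,R^2\le\pi^2$. For such an $R$, let $\beta(R)$ be the smallest positive Neumann eigenvalue, among radial functions, of the ball of radius $R$ in the simply connected $d$-dimensional space of constant curvature~$k$. We set
\[
\Lambda(R):=\frac1{\sn^2(R/2)}
\]
and consider the condition
\begin{equation}\label{H}
\lambda_1\ge\beta(R)\qquad\text{or}\qquad\diam(\M)\le R\,.
\end{equation}
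Our first two results concern surfaces. Below, $j\approx3.8317$ is the first positive zero of the Bessel function of order one.

\begin{Thm}\label{Thm:Rigidity}
Let $d=2$ and assume that~\eqref{H} holds for an admissible $R$. If $0<\lambda<\Lambda(R)$, then every smooth solution of
\begin{equation}\label{EL}
-\,\frac12\,\Delta u+\lambda=e^u
\end{equation}
is constant. In particular, every smooth solution is constant if
\begin{equation}\label{Explicit}
0<\lambda<\frac{\lambda_1}6+\frac{2\,k}3\,,\qquad\text{or if}\quad k=0\quad\text{and}\quad0<\lambda<\frac{4\,\lambda_1}{j^2}\,.
\end{equation}
\end{Thm}

Equation~\eqref{EL} governs the extremals of the Moser-Trudinger-Onofri inequality
\begin{equation}\label{Onofri}
\frac14\int_\M|\nabla u|^2\,d\mu+\lambda\int_\M u\,d\mu\ge\lambda\,\log\int_\M e^u\,d\mu\qquad\forall\,u\in\mathrm H^1(\M)\,.
\end{equation}

\begin{Cor}\label{Cor:Onofri}
Let $d=2$ and let $R$ be admissible. Under~\eqref{H}, Inequality~\eqref{Onofri} holds with $\lambda=\Lambda(R)$. This value is optimal, both here and in Theorem~\ref{Thm:Rigidity}: for every $\lambda>\Lambda(R)$ there is a closed surface satisfying~\eqref{Ric} and both conditions in~\eqref{H}, on which~\eqref{Onofri} fails and~\eqref{EL} has a non-constant solution.
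\end{Cor}

Both statements rest on a comparison theorem valid in every dimension. The isoperimetric profile and the Cheeger constant of $\M$ are
\[
I(s):=\frac1{\vol(\M)}\,\inf\big\{\mathrm{Per}(E)\,:\,\mu(E)=s\big\}\,,\qquad h:=\inf_{0<s\le1/2}\frac{I(s)}s\,.
\]
A \emph{model} is a probability density $J=\phi^n$ on a bounded interval $[a,b]$, where $\phi''+k\,\phi=0$ and $\phi>0$ on $(a,b)$. Its length is $b-a$ and its spectral gap is
\[
\lambda_1[J]:=\inf\left\{\int_a^b|f'|^2\,J\,dr\,:\,f\text{ Lipschitz},\ \int_a^bf\,J\,dr=0,\ \int_a^bf^2\,J\,dr=1\right\}.
\]
For instance, $\beta(R)$ is the spectral gap of the \emph{cone}, that is, of the model proportional to $\sn^n$ on $[0,R]$.

\begin{Thm}\label{Thm:Iso}
Let $d\ge2$ and $s\in(0,1)$. There is a model $J$ on an interval $[a,b]$, with $a<0<b$, such that
\[
\int_a^0J\,dr=s\,,\qquad J(0)=I(s)\,,\qquad\lambda_1[J]\ge\lambda_1\,,\qquad b-a\le\diam(\M)\,.
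\]
Conversely, given $\delta>0$ and a model with $\int_a^0J\,dr=s$, there is a closed manifold satisfying~\eqref{Ric} for which $\lambda_1\ge\lambda_1[J]$, $\diam(\M)\le b-a$ and $I(s)\le J(0)+\delta$.
\end{Thm}

Thus the best lower bound for $I(s)$ that follows from~\eqref{Ric} and from a lower bound on $\lambda_1$ is obtained by minimizing $J(0)$ over models. For the Cheeger constant the minimization can be carried out explicitly. If $2L$ is admissible, let $\gamma(L)$ be the spectral gap of the model proportional to $\cs^n$ on $[-L,L]$.

\begin{Cor}\label{Cor:Buser}
Let $d\ge2$. If $\lambda_1\ge\gamma(L)$, then
\[
h\ge\left(\int_0^L\cs^n(r)\,dr\right)^{-1},
\]
and this bound is optimal for all $d$, $k$ and $L$. In particular, every closed manifold with nonnegative Ricci curvature satisfies
\begin{equation}\label{Buser0}
\lambda_1\le\frac{\pi^2}4\,h^2\,,
\end{equation}
with equality for the product of a flat torus with a long enough circle.
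\end{Cor}

The starting point of this work is the paper~\cite{DEJ} of J.~Dolbeault, M.J.~Esteban and G.~Jankowiak. They prove rigidity for~\eqref{EL} below a constant $\lambda_\star\ge k$, defined by a nonlinear minimization problem, and use it to estimate the largest $\lambda$ for which~\eqref{Onofri} holds. To get a computable criterion, they try to interpolate between curvature and spectral gap, as can be done for subcritical power nonlinearities~\cite{LV,BL,DEL}. On a surface this would give rigidity for
\begin{equation}\label{Theta}
\lambda<(1-\theta)\,\frac{\lambda_1}2+\theta\,k\,.
\end{equation}
They find that their computation, based on Bochner's formula, forces $\theta=1$. The spectral gap also drops out of the inequalities of E.~Fontenas~\cite{Fo} when $d=2$. Theorem~\ref{Thm:Rigidity} shows that~\eqref{Theta} is nevertheless sufficient with $\theta=2/3$, and we prove in Remark~\ref{Rem:Theta} that no smaller $\theta$ will do. The exact dependence on $(k,\lambda_1)$ is not linear and is given by $\Lambda(R)$. Optimality always refers to the class of all surfaces with the given bounds. On an individual surface the best constant can be larger than $\Lambda(R)$, and we do not compare $\Lambda(R)$ with $\lambda_\star$.

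The round sphere and the flat tori are well understood. For the sphere we refer to E.~Onofri~\cite{On}, to~\cite{CK}, and to~\cite{GM,GM2} for $\lambda$ above the conformal value. For flat tori we refer to~\cite{LL,GGHL}, and to the recent paper~\cite{CZ}, which gives a criterion in terms of $\lambda_1\vol(\M)$ in the presence of singular sources. A fourth order counterpart of~\cite{DEJ}, under a positive lower bound on the Ricci curvature, is in~\cite{MWZ}. The passage from an isoperimetric inequality to rigidity is not new. It goes back to S.~Chanillo and M.~Kiessling~\cite{CK} and was developed by C.-S.~Lin and M.~Lucia~\cite{LL,Lu}. We include a short proof of the version that we need.

Isoperimetric comparison under~\eqref{Ric} begins with the L\'evy-Gromov inequality~\cite{Gr}. P.~B\'erard, G.~Besson and S.~Gallot~\cite{BBG} brought in the diameter, and E.~Milman~\cite{Mi} found the optimal bound in terms of curvature, dimension and diameter. If all mention of $\lambda_1$ is removed from Theorem~\ref{Thm:Iso}, what remains is essentially Milman's theorem. Accordingly, the diameter case of Theorem~\ref{Thm:Rigidity} is a combination of known tools. The new point is the inequality $\lambda_1[J]\ge\lambda_1$.

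Upper bounds for $\lambda_1$ in terms of $h$ are due to P.~Buser~\cite{Bu}. M.~Ledoux~\cite{Le} proved them with the heat semigroup, and I.~Agol and B.~Benson~\cite{Be} refined the geometric argument with a Sturm-Liouville problem on one side of a Cheeger minimizer. For nonnegative Ricci curvature, the best earlier bound known to us is $\lambda_1<\pi\,h^2$, by N.~De Ponti and A.~Mondino~\cite{DM}. Like Buser, Agol and Benson, we test the Poincar\'e inequality on a function of the distance to an isoperimetric hypersurface. The difference is that we treat the two sides together and match the volume of each with that of the model. The errors on the two sides then control the mean of the test function, and nothing is lost.

Theorem~\ref{Thm:Iso} is proved in Section~\ref{Sec:Iso}. Sections~\ref{Sec:Rigidity} and~\ref{Sec:Onofri} contain the results on surfaces, and Section~\ref{Sec:Buser} contains the sharp Buser inequality. Section~\ref{Sec:Plane} deals with weights and convex domains in the plane.

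\section{Proof of Theorem~\ref{Thm:Iso}}\label{Sec:Iso}

\subsection*{Preliminaries}
Let $J=\phi^n$ be a model on $[a,b]$. By Sturm-Liouville theory, $\lambda_1[J]$ has an eigenfunction $f$ which is smooth on $[a,b]$ and satisfies
\begin{equation}\label{SL}
-\,(J\,f')'=\lambda_1[J]\,J\,f\,,\qquad f'>0\ \text{ on }(a,b)\,,\qquad f'(a)=f'(b)=0\,.
\end{equation}
This includes the case where $\phi$ vanishes at an endpoint, in which $f$ is a radial eigenfunction on a space of constant curvature. Since $\int_a^bf\,J\,dr=0$, we have $f(a)<0<f(b)$. Differentiating~\eqref{SL}, we find that $\psi=\sqrt J\,f'$ solves
\begin{equation}\label{V}
-\,\psi''+V\,\psi=\lambda_1[J]\,\psi\,,\qquad V:=\frac{n\,(n+2)}4\left(\frac{\phi'}\phi\right)^2+\frac{n\,k}2\,.
\end{equation}
The function $\psi$ is positive, belongs to $\mathrm H^1_0(a,b)$, and $V\psi^2$ is bounded. It is therefore the ground state, and
\begin{equation}\label{Ground}
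\lambda_1[J]=\inf_\chi\frac{\int_a^b\big(|\chi'|^2+V\chi^2\big)\,dr}{\int_a^b\chi^2\,dr}\,,
\end{equation}
where $\chi\ge0$ runs over the nonzero Lipschitz functions with compact support in $(a,b)$. In particular, \emph{restricting a model to a proper subinterval, and normalizing it, strictly increases its spectral gap}. Indeed, in case of equality the ground state of the subinterval, extended by zero, would solve~\eqref{V} on $(a,b)$. It follows that $\beta$ and $\gamma$ are strictly decreasing.

\subsection*{The distance to an isoperimetric hypersurface}
We use the following classical facts, for which we refer to~\cite[Appendix~C]{Gr}, \cite{Mo} and~\cite{Mi}. The infimum $I(s)$ is achieved by an open set $E$. Outside a closed set of dimension at most $d-8$, its boundary is a smooth hypersurface $\Sigma$, whose mean curvature with respect to the outer normal $N$ is a constant $n\,\eta$. Every point of $\partial E$ which is nearest to some point of $\M\setminus\partial E$ belongs to $\Sigma$.

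Let $\mathsf r$ be the signed distance to $\partial E$, negative in $E$. It is $1$-Lipschitz. For $y\in\Sigma$, let $U_y$ be the largest open interval containing $0$ on which $\mathsf r(\exp_y(rN))=r$. The map $(y,r)\mapsto\exp_y(rN)$, with $r\in U_y$, is injective and covers $\M$ up to a null set. Its Jacobian can be written $\phi_y(r)^n$ with $\phi_y>0$, and by the computation of E.~Heintze and H.~Karcher~\cite{HK},
\[
\phi_y''+k\,\phi_y\le0\,,\qquad\phi_y(0)=1\,,\qquad\phi_y'(0)=\eta\,.
\]
Set $\phi=\cs+\eta\,\sn$ and let $U$ be the largest interval containing $0$ on which $\phi>0$. On $U\cap U_y$ the Wronskian $\phi_y'\,\phi-\phi_y\,\phi'$ is nonincreasing and vanishes at $0$. Hence $U_y\subset U$, and $\phi_y/\phi$ is nondecreasing for $r<0$ and nonincreasing for $r>0$. Integrating over $\Sigma$, we see that the image $\nu$ of $\mu$ under $\mathsf r$ is the measure on $U$ given by
\begin{equation}\label{Law}
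d\nu=q\,J\,dr\,,\qquad J:=I(s)\,\phi^n\,,
\end{equation}
where $0\le q\le1$, $q$ is nondecreasing for $r<0$, and $q$ is nonincreasing for $r>0$.

We have $\nu(r<0)=s$ and $\nu(r>0)=1-s$. Since $q\le1$, there are $a<0<b$ in $\overline U$ such that
\begin{equation}\label{Mass}
\int_a^0J\,dr=\nu(r<0)\,,\qquad\int_0^bJ\,dr=\nu(r>0)\,,
\end{equation}
and $\min\mathsf r\le a<b\le\max\mathsf r$. The restriction of $J$ to $[a,b]$ is thus a model of length at most $\diam(\M)$, with $J(0)=I(s)$. It remains to estimate its spectral gap.

\subsection*{A reverse Poincar\'e inequality}
The next lemma is the main step. Its proof uses the differences between an eigenfunction and its extreme values. A one-sided version of this device appears in V.A.~Yudin's bound for spherical designs~\cite{Yu}.

\begin{Lem}\label{Lem:Main}
Assume~\eqref{Law} and~\eqref{Mass}. Let $f$ be as in~\eqref{SL}, extended by $f(a)$ on $(-\infty,a)$ and by $f(b)$ on $(b,\infty)$. Then
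\[
\int|f'|^2\,d\nu\le\lambda_1[J]\,\Var_\nu(f)\,.
\]
\end{Lem}

\begin{proof}
Write $\ell=\lambda_1[J]$ and $p=J(0)\,f'(0)$. Integrating~\eqref{SL} on each side of $0$ gives
\begin{equation}\label{Flux}
p=\ell\int_0^bf\,J\,dr=-\,\ell\int_a^0f\,J\,dr\,.
\end{equation}
On $[0,b]$ the function $Y=J\,f'\,\big(f(b)-f\big)$ is nonnegative, and
\[
-\,Y'=\Big(|f'|^2+\ell\,f\,\big(f(b)-f\big)\Big)\,J\,.
\]
For $t\in(0,1)$, the set $\{r\in(0,b):q(r)>t\}$ is an interval with endpoints $0$ and some $r_t\in[0,b]$. Hence
\[
-\int_0^bq\,Y'\,dr=\int_0^1\big(Y(0)-Y(r_t)\big)\,dt\le Y(0)\,.
\]
Since $f'$ and $f(b)-f$ vanish for $r>b$, this reads
\begin{equation}\label{Right}
\int_{r>0}\big(|f'|^2-\ell\,f^2\big)\,d\nu\le p\,\big(f(b)-f(0)\big)-\ell\,f(b)\int_{r>0}f\,d\nu\,.
\end{equation}
The same argument applied to $J\,f'\,\big(f-f(a)\big)$ on $[a,0]$ gives
\begin{equation}\label{Left}
\int_{r<0}\big(|f'|^2-\ell\,f^2\big)\,d\nu\le p\,\big(f(0)-f(a)\big)-\ell\,f(a)\int_{r<0}f\,d\nu\,.
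\end{equation}
We now use~\eqref{Mass}, which shows that
\begin{align*}
A&:=\int_a^0f\,J\,dr-\int_{r<0}f\,d\nu=\int_a^0\big(f-f(a)\big)\,(1-q)\,J\,dr\ge0\,,\\
B&:=\int_{r>0}f\,d\nu-\int_0^bf\,J\,dr=\int_0^b\big(f(b)-f\big)\,(1-q)\,J\,dr\ge0\,.
\end{align*}
Adding~\eqref{Right} and~\eqref{Left} and using~\eqref{Flux}, we obtain
\[
\int|f'|^2\,d\nu\le\ell\left(\int f^2\,d\nu-|f(a)|\,A-f(b)\,B\right).
\]
The mean $\bar f=\int f\,d\nu$ is equal to $B-A$ and lies in $[f(a),f(b)]$. If $\bar f\ge0$, then $\bar f\le B$ and $\bar f\le f(b)$. If $\bar f<0$, then $|\bar f|\le A$ and $|\bar f|\le|f(a)|$. In both cases $\bar f^{\,2}\le|f(a)|\,A+f(b)\,B$, which proves the lemma.
\end{proof}

The function $f\circ\mathsf r$ is Lipschitz and not constant, and
\[
\lambda_1\,\Var_\nu(f)\le\int_\M|\nabla(f\circ\mathsf r)|^2\,d\mu\le\int|f'|^2\,d\nu\le\lambda_1[J]\,\Var_\nu(f)\,.
\]
This proves the first part of Theorem~\ref{Thm:Iso}.

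\subsection*{Models as limits of closed manifolds}
For the converse we use thin warped products, as in~\cite{Kr,Mi}.

\begin{Lem}\label{Lem:Thin}
Let $J=\phi^n$ be a model with $\phi>0$ on $[a,b]$. For small $\varepsilon>0$ there is a smooth metric $g_\varepsilon=dr^2+F(r)^2\,g_{\Sph^n}$, $r\in[a,b]$, on the $d$-dimensional sphere, which satisfies~\eqref{Ric} and has diameter $b-a$. As $\varepsilon\to0$, its volume tends to $0$, the density $F^n/\int_a^bF^n$ stays bounded and tends to $J$ locally uniformly on $(a,b)$, and $\liminf\lambda_1(g_\varepsilon)\ge\lambda_1[J]$.
\end{Lem}

\begin{proof}
The function $F_0=\min\{\sn(r-a),\,\varepsilon\,\phi(r),\,\sn(b-r)\}$, defined near $[a,b]$, satisfies $F_0''+k\,F_0\le0$. Equality holds except at two corners in $(a,b)$, which tend to $a$ and $b$ as $\varepsilon\to0$. Let $F=F_0*\zeta$, where $\zeta\ge0$ is smooth and even, has very small support, and $\int\zeta\,\cs\,dr=1$. This convolution fixes the solutions of $\phi''+k\,\phi=0$. So $F=F_0$ away from the corners, and on $(a,b)$ we have $0<F\le\varepsilon\,\phi$ and $F''+k\,F\le0$. The metric is smooth at both poles, and the claims on the diameter, the volume and the density follow.

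The curvature operator has eigenvalues $-F''/F\ge k$ and, if $d\ge3$, $(1-|F'|^2)/F^2$. So~\eqref{Ric} holds if $Q:=|F'|^2+k\,F^2\le1$. Suppose that $Q(r)>1$. For small $\varepsilon$ this forces $|F'(r)|>1/2$, say $F'(r)>1/2$. Since $F''\le|k|\,F=O(\varepsilon)$, we have $F'>0$ on $[a,r]$. There $Q'=2\,F'\,(F''+k\,F)\le0$, so that $Q(r)\le Q(a)=1$, a contradiction.

Finally, consider a sequence $\varepsilon\to0$ along which $\lambda_1(g_\varepsilon)$ has a finite limit. Non-radial modes have eigenvalues at least $n/\max F^2$, so a first eigenfunction $f_\varepsilon$ eventually depends only on $r$. Normalize it by $\max|f_\varepsilon|=1$. The Wronskian $F'\phi-F\phi'$ is nonincreasing and vanishes at $c=(a+b)/2$. Hence $F/\phi$ is nondecreasing on $[a,c]$, and
\[
|f_\varepsilon'(r)|\le\lambda_1(g_\varepsilon)\,F(r)^{-n}\int_a^rF^n\,dt
\]
is bounded on $[a,c]$, uniformly in $\varepsilon$. The same holds on $[c,b]$. A subsequence converges uniformly to a nonzero Lipschitz function $f$ with $\int f\,J\,dr=0$. By lower semicontinuity, $\int|f'|^2J\,dr\le\lim\lambda_1(g_\varepsilon)\int f^2J\,dr$.
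\end{proof}

Given any model, we restrict it to $[a+\tau,b-\tau]$ with $\tau>0$ small, which strictly increases the spectral gap, and apply Lemma~\ref{Lem:Thin}. The set $\{r<r_0\}$ of measure $s$ has normalized perimeter as close to $J(0)$ as we wish. This completes the proof of Theorem~\ref{Thm:Iso}.\qed

\section{Proof of Theorem~\ref{Thm:Rigidity}}\label{Sec:Rigidity}

\subsection*{The length of the model}
The following lemma holds in any dimension. Related monotonicity properties of the models are used in~\cite{Kr,BQ}.

\begin{Lem}\label{Lem:Length}
A model of length $L$ satisfies $\lambda_1[J]\le\beta(L)$.
\end{Lem}

\begin{proof}
We compare the potential $V$ in~\eqref{V} with that of the cone. Assume first that $\phi'$ does not change sign, say $\phi'\ge0$ after a reflection. The Wronskian $\phi(r)\cs(r-a)-\phi'(r)\sn(r-a)$ is equal to $\phi(a)\ge0$, so
\[
0\le\frac{\phi'(r)}{\phi(r)}\le\frac{\cs(r-a)}{\sn(r-a)}\,,
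\]
and the claim follows from~\eqref{Ground}. If $\phi'$ changes sign, then $k\ne0$ and, after a translation, $\phi$ is a multiple of $\cs$. For $k<0$ we conclude in the same way, because $(\phi'/\phi)^2<|k|$ while $(\cs/\sn)^2>|k|$.

For $k>0$ we may take $k=1$. Then $V$ is defined on $(-\pi/2,\pi/2)$ and is an increasing function of $|r|$. The cone of length $L$ corresponds to the interval $(\pi/2-L,\pi/2)$, which is mapped onto $(a,b)$ by the reflection about $c=\frac12\,(a+\frac\pi2)\ge0$. Given a test function $\chi\ge0$ for the cone, let $\tilde\chi(r)$ be the larger of $\chi(r)$ and $\chi(2c-r)$ if $r\le c$, and the smaller if $r>c$. Then $\tilde\chi$ has compact support in $(a,b)$, and the $\mathrm L^2$ norms of $\tilde\chi$ and $\tilde\chi'$ are those of $\chi$ and $\chi'$. Since $V(r)\le V(2c-r)$ for $a<r<c$, we also have $\int V\tilde\chi^2\le\int V\chi^2$. Again~\eqref{Ground} gives the claim.
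\end{proof}

As $\beta$ is strictly decreasing, we conclude that \emph{under~\eqref{H}, the model of Theorem~\ref{Thm:Iso} has length at most $R$}. So in every dimension the isoperimetric bound of~\cite{Mi} for manifolds of diameter at most $R$ also holds when $\lambda_1\ge\beta(R)$, whatever the diameter.

\subsection*{An isoperimetric inequality on surfaces}
Let $d=2$ and let $J$ be a model of length $L$. Regard $J^2$ as a function of $s=\int_a^rJ\,dt$. Its first derivative is $2\,J'$ and its second derivative is $-2\,k$. With $J_a=J(a)$ and $J_b=J(b)$, it follows that
\begin{align*}
J^2&=k\,s\,(1-s)+J_a^2\,(1-s)+J_b^2\,s\\
&=\big(k+(J_a+J_b)^2\big)\,s\,(1-s)+\big(J_a\,(1-s)-J_b\,s\big)^2\,.
\end{align*}
If $c$ is the midpoint of $[a,b]$, the even part of $J$ about $c$ is $J(c)\cs(r-c)$. Hence $1=2\,J(c)\sn(L/2)$ and $J_a+J_b=2\,J(c)\cs(L/2)$. Since $\cs^2+k\,\sn^2=1$, we get $k+(J_a+J_b)^2=\Lambda(L)$. The function $\Lambda$ is decreasing. By Theorem~\ref{Thm:Iso}, Condition~\eqref{H} therefore implies
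\begin{equation}\label{Iso2}
I(s)^2\ge\Lambda(R)\,s\,(1-s)\qquad\forall\,s\in(0,1)\,.
\end{equation}

\subsection*{From isoperimetry to rigidity}
This step follows the method of~\cite{CK,LL,Lu}. Let $u$ be a non-constant solution of~\eqref{EL} with $\lambda>0$, and let $\rho=e^u/\lambda$. Then $\int_\M\rho\,d\mu=1$ and $-\Delta u=2\,\lambda\,(\rho-1)$. Let $s(t)=\mu(\rho>t)$ and let $\rho^*$ be the nonincreasing rearrangement of $\rho$ on $[0,1]$. As $\M$ is connected, $\rho^*$ is continuous and $\rho^*(s(t))=t$ for $\min\rho<t<\max\rho$. The function
\[
C(\sigma):=\int_0^\sigma(\rho^*-1)\,d\sigma'
\]
is concave, vanishes at $0$ and $1$, and is positive in between.

Let $t\in(\min\rho,\max\rho)$ be a regular value. With the length element divided by $\vol(\M)$, the divergence theorem and the coarea formula give
\[
\int_{\rho=t}|\nabla\rho|=t\int_{\rho=t}|\nabla u|=2\,\lambda\,t\,C(s(t))\,,\qquad\int_{\rho=t}\frac1{|\nabla\rho|}=-\,s'(t)\,.
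\]
By the Cauchy-Schwarz inequality and~\eqref{Iso2},
\begin{equation}\label{Level}
\Lambda(R)\,s(t)\,\big(1-s(t)\big)\le-\,2\,\lambda\,\frac d{dt}\,\Phi(s(t))\,,\qquad\Phi(\sigma):=\int_0^\sigma C\,\rho^*\,d\sigma'\,.
\end{equation}
By Sard's theorem this holds for almost every $t$. Since $\Phi\circ s$ is nonincreasing, the integral of the right-hand side is at most
\[
2\,\lambda\,\Phi(1)=2\,\lambda\int_0^1C\,(1+C')\,d\sigma=2\,\lambda\int_0^1C\,d\sigma\,.
\]
On the left we write $s\,(1-s)=\int_0^s(1-2\sigma)\,d\sigma$ and use Fubini's theorem:
\[
\int_{\min\rho}^{\max\rho}s(t)\,\big(1-s(t)\big)\,dt=\int_0^1(1-2\sigma)\,\rho^*\,d\sigma=\int_0^1(1-2\sigma)\,C'\,d\sigma=2\int_0^1C\,d\sigma\,.
\]
Hence $\Lambda(R)\le\lambda$, which proves the first assertion of Theorem~\ref{Thm:Rigidity}.

\subsection*{Explicit bounds}
For the cone of length $R$ we have $J_a=0$, so that $J^2=s\,(\Lambda(R)-k\,s)$ and
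\begin{equation}\label{Cone}
\beta(R)=\inf\left\{\int_0^1s\,\big(\Lambda(R)-k\,s\big)\,|f'|^2\,ds\,:\,\int_0^1f\,ds=0,\ \int_0^1f^2\,ds=1\right\}.
\end{equation}
The choice $f=\sqrt{12}\,(s-\frac12)$ gives
\begin{equation}\label{Tangent}
\beta(R)\le6\,\Lambda(R)-4\,k\,.
\end{equation}
Assume that $\lambda_1/6+2k/3$ is positive. This number is at least $k$, by Lichnerowicz's inequality $\lambda_1\ge2k$, so it is equal to $\Lambda(R)$ for some admissible $R$. Then~\eqref{Tangent} says that $\beta(R)\le\lambda_1$. If $k=0$, then $\beta(R)=j^2/R^2$ and $\Lambda(R)=4/R^2$, and we take $R=j/\sqrt{\lambda_1}$. This proves~\eqref{Explicit}.\qed

\section{Proof of Corollary~\ref{Cor:Onofri}}\label{Sec:Onofri}

As in~\cite{DEJ}, we consider the functional
\[
\mathcal F_\lambda[u]:=\frac14\int_\M|\nabla u|^2\,d\mu+\lambda\int_\M u\,d\mu-\lambda\,\log\int_\M e^u\,d\mu\,.
\]
The Moser-Trudinger inequality on closed surfaces~\cite{Fn} states that $\mathcal F_\lambda$ is bounded below when $\lambda=4\pi/\vol(\M)$. For $0<\lambda<4\pi/\vol(\M)$ it is therefore coercive modulo constants. It then has a minimizer, which is smooth and solves~\eqref{EL} after the addition of a constant.

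Applying~\eqref{Iso2} to small geodesic discs shows that $\Lambda(R)\le4\pi/\vol(\M)$. For $0<\lambda<\Lambda(R)$, a minimizer thus exists, and it is constant by Theorem~\ref{Thm:Rigidity}. Hence $\mathcal F_\lambda\ge0$, and we let $\lambda\to\Lambda(R)$.

Now let $\lambda>\Lambda(R)$. On the cone of length $R$, take $u=-\,2\log(s+\delta)$ with $s=\int_0^rJ\,dt$. As $\delta\to0$,
\[
\frac14\int_0^R|u'|^2\,J\,dr=\int_0^1\frac{s\,(\Lambda(R)-k\,s)}{(s+\delta)^2}\,ds=\Lambda(R)\,|\log\delta|+O(1)\,,
\]
while $\int u\,J\,dr=O(1)$ and $\log\int e^uJ\,dr=|\log\delta|+O(1)$. Fix $\delta$ so small that
\[
\frac14\int|u'|^2\,J\,dr+\lambda\int u\,J\,dr-\lambda\,\log\int e^u\,J\,dr<0\,.
\]
This strict inequality persists if the model is restricted to $[\tau,R-\tau]$ with $\tau$ small, and the spectral gap is then larger than $\beta(R)$. For small $\varepsilon$, the surface given by Lemma~\ref{Lem:Thin} satisfies both conditions in~\eqref{H}, as well as $\mathcal F_\lambda[u]<0$ and $\lambda<4\pi/\vol(\M)$. On this surface~\eqref{Onofri} fails, and a minimizer of $\mathcal F_\lambda$ provides a non-constant solution of~\eqref{EL}.\qed

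\begin{Rem}\label{Rem:Theta}
\emph{The value $\theta=2/3$ is the smallest for which~\eqref{Theta} implies rigidity on all surfaces.} Take $k=1$ and $\Lambda(R)=1+\varepsilon$, and let $f_\varepsilon$ be the increasing minimizer in~\eqref{Cone}. The Legendre operator $-\frac d{ds}\,s\,(1-s)\,\frac d{ds}$ has eigenvalues $0,2,6,\dots$, so by~\eqref{Tangent}
\[
2+6\,\varepsilon\ge\beta(R)=\int_0^1s\,(1-s)\,|f_\varepsilon'|^2\,ds+\varepsilon\int_0^1s\,|f_\varepsilon'|^2\,ds\ge2+\varepsilon\int_0^1s\,|f_\varepsilon'|^2\,ds\,,
\]
and $f_\varepsilon\to\sqrt{12}\,(s-\frac12)$ in $\mathrm L^2$. By lower semicontinuity, $\beta(R)=2+6\,\varepsilon+o(\varepsilon)$. If~\eqref{Theta} implies rigidity for some $\theta\le1$, then Corollary~\ref{Cor:Onofri} gives $\frac12\,(1-\theta)\,\beta(R)+\theta\le1+\varepsilon$. Letting $\varepsilon\to0$, we get $3\,(1-\theta)\le1$.
\end{Rem}

\begin{Rem}
Let $d=2$ and $k=-1$. The potential of the cone is $\frac34\coth^2r-\frac12$, so $\beta(R)$ decreases to $1/4$ as $R\to\infty$. Hence a lower bound on $\lambda_1$ gives a uniform positive constant in~\eqref{Onofri}, on all surfaces of curvature at least $-1$, if and only if that bound is larger than $1/4$.
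\end{Rem}

\begin{Ex}
On the unit sphere we can take $R=\pi$, and we recover Onofri's inequality. On the real projective plane we have $k=1$ and $\lambda_1=6=\beta(\pi/2)$, so that~\eqref{Onofri} holds with $\lambda=2$. This is $4\pi/\vol(\M)$, the largest value allowed by concentration at a point.
\end{Ex}

\begin{Ex}
Expanding~\eqref{Onofri} about a constant shows that $\lambda\le\lambda_1/2$. On every surface of nonnegative curvature, the best constant therefore lies between $4\,\lambda_1/j^2\approx0.272\,\lambda_1$ and $\lambda_1/2$. On the hexagonal flat torus of unit area, where $\lambda_1=8\pi^2/\sqrt3$, our lower bound is about $12.42$, and the best constant cannot exceed $4\pi\approx12.57$.
\end{Ex}

\section{Proof of Corollary~\ref{Cor:Buser}}\label{Sec:Buser}

We return to an arbitrary dimension. For $\eta\in\R$, consider $\phi_\eta=\cs+\eta\,\sn$ on the largest interval containing $0$ on which it is positive. We use the volume $x=\int_0^r\phi_\eta^n\,dt$ as a variable and write $P_\eta(x)=\phi_\eta(r)^n$. Note that $P_{-\eta}(x)=P_\eta(-x)$.

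Assume that $P_\eta$ is defined on $[-m,m]$, and let $G(\eta,m)$ be the spectral gap of the corresponding model. If $f$ is as in~\eqref{SL}, then $y=\phi_\eta^n\,f'$, as a function of $x$, is a positive solution of $-\,y''=G(\eta,m)\,P_\eta^{-2}\,y$ which vanishes at $\pm m$. Hence
\begin{equation}\label{Dual}
G(\eta,m)=\inf_{y\in\mathrm H^1_0(-m,m)\setminus\{0\}}\frac{\int_{-m}^m|y'|^2\,dx}{\int_{-m}^my^2\,P_\eta^{-2}\,dx}\,.
\end{equation}

\begin{Lem}\label{Lem:Sym}
If $P_\eta$ is defined on $[-m,m]$, then so is $P_0$, and $G(\eta,m)\le G(0,m)$.
\end{Lem}

\begin{proof}
By symmetry we may assume that $\eta>0$. To the right of $0$, the function $\phi_\xi$ increases with $\xi$, and so does the volume available there. Since $P_{-\eta}$ is defined on $[0,m]$, so is $P_\xi$ for every $\xi\ge-\eta$. In particular $P_0$ is defined on $[-m,m]$. We claim that
\begin{equation}\label{Reflect}
P_{-\xi}(x)\le P_\xi(x)\qquad\text{for }0<\xi\le\eta\text{ and }0\le x\le m\,.
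\end{equation}
This says that $P_\xi(-x)\le P_\xi(x)$, which is clear if $\phi_\xi$ is monotone. Otherwise $\phi_\xi$ is a multiple of a translate of $\cs$, and $P_\xi$ is a function of $|x-x_0|$ for some $x_0$. If $k>0$ this function is decreasing and $x_0>0$. If $k<0$ it is increasing and $x_0<0$. In both cases~\eqref{Reflect} holds.

Fix $x\in(0,m]$ and set
\[
T(\xi):=\int_0^xP_\xi(t)^{-2}\,dt=\int_0^{r(\xi)}\phi_\xi^{-n}\,dr\,,\qquad\text{where}\quad\int_0^{r(\xi)}\phi_\xi^n\,dr=x\,.
\]
The function $w_\xi=\partial_\xi\log\phi_\xi=\sn/\phi_\xi$ has derivative $\phi_\xi^{-2}$ with respect to $r$. In the volume variable it is therefore given by $w_\xi(t)=\int_0^tP_\xi^{-1-2/n}\,dt'$. Differentiating the two integrals above with respect to $\xi$ and eliminating $r'(\xi)$, we get
\[
T'(\xi)=-\,n\int_0^xw_\xi(t)\,\big(P_\xi(t)^{-2}+P_\xi(x)^{-2}\big)\,dt\,.
\]
By~\eqref{Reflect}, $T'(-\xi)\le T'(\xi)$ for $0<\xi\le\eta$. So $T(\xi)+T(-\xi)$ is nondecreasing on $[0,\eta]$, and
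\begin{equation}\label{Resist}
\int_{-x}^xP_\eta^{-2}\,dt\ge\int_{-x}^xP_0^{-2}\,dt\qquad\forall\,x\in(0,m]\,.
\end{equation}
The positive minimizer $y_0$ of~\eqref{Dual} for $\eta=0$ is even and concave, so its superlevel sets are intervals centered at $0$. Hence~\eqref{Resist} gives $\int y_0^2\,P_\eta^{-2}\ge\int y_0^2\,P_0^{-2}$, and the lemma follows from~\eqref{Dual}.
\end{proof}

Let $m=\int_0^L\cs^n\,dr$, and suppose that $s/I(s)>m$ for some $s\le1/2$. The model of Theorem~\ref{Thm:Iso} has the form $J=I(s)\,\phi_\eta^n$. In the variable $x$ it occupies the interval with endpoints $-s/I(s)$ and $(1-s)/I(s)$, whose interior contains $[-m,m]$. By strict monotonicity and Lemma~\ref{Lem:Sym},
\[
\lambda_1\le\lambda_1[J]<G(\eta,m)\le G(0,m)=\gamma(L)\,.
\]
Thus $\lambda_1\ge\gamma(L)$ implies $h\ge1/m$. Optimality follows from the converse in Theorem~\ref{Thm:Iso}, applied with $s=1/2$ to the model $\cs^n/(2m)$ on $[-L,L]$.

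If $k=0$, then $\gamma(L)=\pi^2/(4L^2)$ and $m=L$, which gives~\eqref{Buser0}. On the product of a flat torus with a circle of large length $4L$, we have $\lambda_1=\pi^2/(4L^2)$, and cutting the circle in two halves shows that $h\le1/L$. So equality holds in~\eqref{Buser0}.\qed

\section{Weights and convex domains in the Euclidean plane}\label{Sec:Plane}

Let $w$ be a probability density on $\R^2$ such that $(1+|x|^2)^2\,w$ extends, by stereographic projection, to a smooth positive function on $\Sph^2$. Let $\lambda_1(w)$ be the best constant in the inequality $\int_{\R^2}|\nabla u|^2\,dx\ge\lambda_1(w)\,\Var_{w\,dx}(u)$, and define
\[
\Lambda_\star:=\inf_{\R^2}\frac{-\,\Delta\log w}{8\,\pi\,w}\,,\qquad\Lambda_w:=\frac23\,\Lambda_\star+\frac{\lambda_1(w)}{24\,\pi}\,.
\]
The constant $\Lambda_\star$ was introduced in~\cite[Section~4]{DEJ}. It is shown there to give rigidity among radial solutions when the weight is radial, and to give an Onofri inequality provided the extremals are radial. For the present class of weights no symmetry is needed, and the constant improves, since $\Lambda_w\ge\Lambda_\star$ by Lichnerowicz's inequality.

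\begin{Cor}
Assume that $\Lambda_w>0$. If $0<\lambda<\Lambda_w$, then $u=0$ is the only bounded solution of $-\Delta u=8\,\pi\,\lambda\,(e^u-1)\,w$ on $\R^2$. Moreover, for all $u\in\mathrm L^1(w\,dx)$ with $\nabla u\in\mathrm L^2(\R^2)$,
\[
\frac1{16\,\pi}\int_{\R^2}|\nabla u|^2\,dx\ge\Lambda_w\left(\log\int_{\R^2}e^u\,w\,dx-\int_{\R^2}u\,w\,dx\right).
\]
\end{Cor}

\begin{proof}
The metric $w\,|dx|^2$ extends to a smooth metric on $\Sph^2$ with area $1$, spectral gap $\lambda_1(w)$ and curvature at least $k=4\pi\Lambda_\star$. Bounded solutions extend smoothly across the pole. As at the end of Section~\ref{Sec:Rigidity}, Condition~\eqref{H} holds with $\Lambda(R)=\lambda_1(w)/6+2k/3=4\pi\Lambda_w$. We conclude by Theorem~\ref{Thm:Rigidity} and Corollary~\ref{Cor:Onofri}.
\end{proof}

The weights with Gaussian decay considered in~\cite{DEJ} for chemotaxis in the whole plane are not in this class. Our method does apply to the Keller-Segel model in a bounded convex domain $\Omega\subset\R^2$, whose stationary states of mass $M$ solve
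\begin{equation}\label{KS}
-\,\Delta c=M\left(\frac{e^c}{\int_\Omega e^c\,dx}-\frac1{|\Omega|}\right)\quad\text{in }\Omega\,,\qquad\partial_Nc=0\quad\text{on }\partial\Omega\,.
\end{equation}

\begin{Cor}
Let $\Omega\subset\R^2$ be bounded, smooth and convex, with diameter $D$ and first positive Neumann eigenvalue $\lambda_1(\Omega)$. Every smooth solution of~\eqref{KS} is constant if
\[
0<M<8\,|\Omega|\,\max\left\{\frac{\lambda_1(\Omega)}{j^2},\frac1{D^2}\right\}.
\]
\end{Cor}

\begin{proof}
Map a hemisphere conformally onto $\Omega$ and reflect the conformal factor across the equator. This represents the double of $\Omega$ by a metric $e^{2v}g_{\Sph^2}$ with $v$ Lipschitz, and convexity means that $1-\Delta v\ge0$ in the sense of distributions. The metrics $e^{2v_t}g_{\Sph^2}$, with $v_t=e^{t\Delta}v$, are smooth and have nonnegative curvature. They converge uniformly as $t\to0$, so areas, lengths, diameters and spectral gaps converge.

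The spectral gap of the double is the smaller of $\lambda_1(\Omega)$ and the first Dirichlet eigenvalue, which is $\lambda_1(\Omega)$ by P\'olya's inequality~\cite{Po}. Its diameter is at most $D$, because any two of its points lie on the double of a chord. Hence~\eqref{Iso2} holds on the double with $\Lambda(R)=4\max\{\lambda_1(\Omega)/j^2,1/D^2\}$. Applying it to symmetric sets, we see that it also holds in $\Omega$ for the relative perimeter.

Up to an additive constant, $c$ solves~\eqref{EL} with $2\lambda=M/|\Omega|$. The Neumann condition removes the boundary term in the divergence theorem, so~\eqref{Level} and its integration are unchanged. A non-constant solution therefore requires $M\ge2\,|\Omega|\,\Lambda(R)$.
\end{proof}

\end{document}
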